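\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cp}{\diamondsuit}
\newcommand{\rH}{\widetilde H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\lk}{lk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The Collapsibility Threshold for Random Clique Complexes]{The Collapsibility Threshold for Random Clique Complexes and the Bouquet of Spheres Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge2$ we determine the threshold for $d$-collapsibility of the clique complex $X(n,p)$ of an Erd\H{o}s--R\'enyi graph. Let $\gamma_d=\min_{t>0}t/(1-e^{-t})^d$ and suppose that $np^d\to c$. If $c<\gamma_d$, then with high probability the only obstructions are disjoint boundaries of cross-polytopes. If $c>\gamma_d$, then a positive proportion of the $d$-faces survive every sequence of collapses. We also show that integer homology vanishes at the same sharp threshold as rational homology. Together these results prove Kahle's Bouquet of Spheres conjecture.
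\end{abstract}

\maketitle

\section{Introduction}

A random graph of average degree $c<1$ is nearly a forest, while for $c>1$ a positive proportion of its edges survive the repeated removal of leaves. In higher dimensions the removal of a leaf becomes a simplicial collapse, and one can ask at what density a random complex stops collapsing to a given dimension. This paper answers that question for clique complexes.

The clique complex of a graph has the complete subgraphs as its faces. We write $X\sim X(n,p)$ when $X$ is the clique complex of the random graph $G(n,p)$ on $[n]=\{1,\dots,n\}$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. A complex is \emph{$d$-collapsible} if it collapses to a complex of dimension less than $d$.

In the Linial--Meshulam model $Y_d(n,p)$ the answer is known. Aronshtam, Linial, {\L}uczak and Meshulam \cite{ALLM} and Aronshtam and Linial \cite{AL} showed that, apart from boundaries of simplices, the obstructions to $d$-collapsibility appear at $p=\gamma_d/n$, where
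$$\gamma_d=\min_{t>0}\frac{t}{(1-e^{-t})^d},\qquad \gamma_2\approx2.455,\quad\gamma_3\approx3.089 .$$

For $X(n,p)$, Malen \cite{Malen} proved $d$-collapsibility w.h.p.\ when $p\le n^{-1/d-\epsilon}$; his $k+1$ is our $d$. The case $d=2$ is due to Costa, Farber and Horak \cite{CFH}, and Kogan \cite{Kogan} has results on the exponents in multiparameter models. The strongest earlier result we know of is Newman's \cite{Newman}. It involves the boundary $\cp_d$ of the $(d+1)$-dimensional cross-polytope, which is the clique complex of $K_{2d+2}$ minus a perfect matching. Newman showed that if $np^d$ is a constant less than $(2^{2d+1}d)^{-d}$, then w.h.p.\ everything of dimension at least $d$ can be collapsed except for copies of $\cp_d$. He also suggested that the local analysis of $Y_d(n,p)$ should carry over to $X(n,p)$, and identified large cores as the main difficulty. Our main result confirms this for collapsibility.

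\begin{thm}\label{thm:main}
Fix $d\ge2$ and let $X\sim X(n,p)$.
\begin{enumerate}
\item[(a)] Suppose $np^d\to c<\gamma_d$. Then w.h.p.\ the copies of $\cp_d$ in $X$ are vertex-disjoint, and $X$ collapses to a complex of dimension at most $d$ whose $d$-faces are exactly the $d$-faces of these copies. Moreover,
$$\Prob(X\text{ is $d$-collapsible})\to\exp\left(-\frac{c^{2d+2}}{2^{d+1}(d+1)!}\right).$$
\item[(b)] Suppose $np^d\to c$ with $\gamma_d<c<\infty$. Then w.h.p.\ at least one twentieth of the $d$-faces of $X$ survive every sequence of collapses.
\item[(c)] Fix $\epsilon>0$. If $np^d\ge\gamma_d+\epsilon$ and $p\le n^{-\epsilon}$, then w.h.p.\ $X$ is not $d$-collapsible.
\end{enumerate}
\end{thm}

For $d=2$, part (a) raises Newman's bound on $np^2$ from $1/4096$ to $2.455\ldots$, and part (b) shows that the new bound is optimal. The proof does not count cores. It uses only neighborhoods of radius $O(\log\log n)$, an idea that we take from Riordan's work on cores of random graphs \cite{Riordan}.

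Malen's motivation was Kahle's conjecture \cite{K14} that for $k\ge3$ and $p=n^{-\alpha}$ with $1/(k+1)<\alpha<1/k$, the complex $X$ is w.h.p.\ homotopy equivalent to a bouquet of $k$-spheres. In Section~\ref{sec:bouquet} we find the sharp threshold for the vanishing of integer homology, and deduce the conjecture in a wider range.

\begin{thm}\label{thm:bouquet}
Fix $k\ge3$ and $\epsilon>0$, and let $X\sim X(n,p)$ with
$$np^k\ge\left(\tfrac{k+1}2+\epsilon\right)\log n .$$
If $np^{k+1}\to0$, then w.h.p.\ $X$ is homotopy equivalent to a bouquet of $k$-spheres. More generally, if $np^{k+1}\to c<\gamma_{k+1}$, then w.h.p.\ $X$ is homotopy equivalent to a bouquet of $k$-spheres together with one $(k+1)$-sphere for each copy of $\cp_{k+1}$.
\end{thm}

Both hypotheses of the first statement are sharp. If $np^k=(\frac{k+1}2-\epsilon)\log n$, then w.h.p.\ $H_{k-1}(X;\Q)\ne0$ by \cite{K14}. If $np^{k+1}\to c\in(0,\gamma_{k+1})$, then a $(k+1)$-sphere is present with probability bounded away from zero.

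\section{Background and Definitions}

Faces are identified with their vertex sets, and $G$ denotes the graph of the clique complex $X$. For a vertex set $U$, let $X[U]$ be the induced subcomplex, $e(U)$ the number of edges inside $U$, and $N(U)$ the set of vertices adjacent to every vertex of $U$. Thus the link of a vertex $v$ is $\lk v=X[N(v)]$. The \emph{sides} of a $d$-face are its $(d-1)$-faces. A set of $d$-faces is \emph{strongly connected} if any two members are joined by a sequence of members in which consecutive ones share a side.

If $\tau$ is the only face properly containing a nonempty face $\sigma$, then the removal of $\sigma$ and $\tau$ is an \emph{elementary collapse}. All collapses below are elementary. With $d$ understood, a face is \emph{high} if its dimension is at least $d$, and the collapse $(\sigma,\tau)$ is high if $\tau$ is. Whether a high collapse is available depends only on which high faces are present. So to remove high faces we need only high collapses, and we may ignore the other faces.

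Homology has integer coefficients unless we say otherwise. A complex is \emph{$j$-acyclic} if $\rH_i=0$ for all $i\le j$; in particular $(-1)$-acyclic means that there is a vertex. For a vertex $v$ of a complex $Y$ we have the Mayer--Vietoris sequence
\begin{equation}\label{eq:MV}
\rH_j(\lk v)\to\rH_j(Y-v)\to\rH_j(Y)\to\rH_{j-1}(\lk v).
\end{equation}

A \emph{$q$-random} subset contains each element independently with probability $q$. We use the Chernoff bounds and Harris's inequality \cite{JLR}. We also use the BK inequality \cite{BK}: the probability that several increasing events are witnessed by pairwise disjoint sets of edges is at most the product of their probabilities. Two results of Kahle will be needed.

\begin{thm}[{\cite[Theorem 3.4]{K09}, \cite[Theorem 1.1]{K14}}]\label{thm:kahle}
Fix $j\ge1$ and $\epsilon>0$, and let $X\sim X(n,p)$.
\begin{enumerate}
\item[(i)] If $np^{2j+1}\ge(2j+1+\epsilon)\log n$, then w.h.p.\ $X$ is $j$-connected.
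\item[(ii)] If $np^j\ge j+1+\epsilon$ and $np^{j+1}\le(\frac j2+1-\epsilon)\log n$, then w.h.p.\ $H_j(X;\Q)\neq0$.
\end{enumerate}
\end{thm}

Finally we describe the trees used in Section~\ref{sec:main}. Fix $d\ge2$ and put $K=\binom{d+1}2$. An \emph{arrow} is a pair $(\sigma,v)$ with $\sigma$ a $(d-1)$-face and $v\in N(\sigma)$. Its \emph{face} is $\sigma\cup\{v\}$, its \emph{base} is $\sigma$, and its \emph{exits} are the other $d$ sides of its face. Each $d$-face carries $d+1$ arrows.

A \emph{tree} is grown from an arrow $(\sigma,v)$ as follows. At the start the vertices of $\sigma\cup\{v\}$ are \emph{used}, and the only \emph{node} is the root $v$, with depth $0$ and base $\sigma_v=\sigma$. In each step we choose a node $w$, an exit $\rho$ of $(\sigma_w,w)$ and an unused vertex $x\in N(\rho)$, and \emph{attach $x$ at $\rho$}. The vertex $x$ is then used, and it becomes a child of $w$ with base $\sigma_x=\rho$. The \emph{branch} of a node consists of the node and its descendants. A tree is \emph{full of depth $r$} if it has depth $r$ and every node of smaller depth has exactly one child at each exit.

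The \emph{tree edges} are the edges inside $\sigma$ and those joining a node to its base. Any other edge of $G$ between used vertices is \emph{extra}. Every vertex of $\sigma_w$ lies in $\sigma$ or is an ancestor of $w$. Hence, if $U$ consists of $\sigma$ and a set of nodes closed under taking ancestors, then $U$ spans exactly $d|U|-K$ tree edges.

\begin{lem}\label{lem:collision}
Let $\rho$ be an exit of a node $w$, and suppose that $x\in N(\rho)\setminus\sigma_w$ is not attached at $\rho$. Then some edge from $x$ to $\rho$ is not a tree edge and has an end in the branch of $w$.
\end{lem}

\begin{proof}
We have $w\in\rho$. If $xw$ is not a tree edge, we are done. Otherwise $x$ is a node with $w\in\sigma_x$, so $x$ is a descendant of $w$. Since $\sigma_x\ne\rho$, there is $z\in\rho\setminus\sigma_x$. This vertex was used before $x$, so $xz$ is not a tree edge.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

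Part (a) will follow from Theorem~\ref{thm:det}, a deterministic criterion, and Lemma~\ref{lem:sub}, which verifies its hypotheses. Part (b) will follow from Lemma~\ref{lem:closed}, a deterministic obstruction, and Lemma~\ref{lem:super}, which finds this obstruction in $X(n,p)$.

\begin{thm}\label{thm:det}
Let $d\ge2$, $r\ge1$ and $\ell\ge d+1+2r(K+1)$. Suppose that $G$ contains no full tree of depth $r$, and that $e(U)\le d|U|$ whenever $|U|\le\ell$. Then the copies of $\cp_d$ in $X$ are vertex-disjoint, and $X$ collapses to a complex whose high faces are exactly the $d$-faces of these copies.
\end{thm}

We first treat graphs with no dense subgraph at all. The next lemma uses Malen's method of collapsing around a vertex of small degree \cite{Malen}, and it is essentially a case of a lemma of Newman \cite{Newman}.

\begin{lem}\label{lem:small}
Let $d\ge2$, and let $Y$ be a clique complex in which every vertex set satisfies $e(U)\le d|U|$. Then $Y$ collapses to a complex in which every high face is a $d$-face of a copy of $\cp_d$.
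\end{lem}

\begin{proof}
Let $P_j$ be the statement that a clique complex with at most $2j+2$ vertices is $j$-collapsible or equals $\cp_j$. The statement $P_1$ holds by inspection. The lemma for $d$ implies $P_d$, because a clique complex on at most $2d+2$ vertices is either a cone or has maximum degree at most $2d$. So it suffices to deduce the lemma from $P_{d-1}$. We use induction on the number of vertices, and may assume that $Y$ is connected.

Suppose that some vertex $v$ has a $(d-1)$-collapsible link. Adding $v$ to each face in a collapsing sequence for the link gives collapses of $Y$, after which the high faces are those of $Y-v$. The inductive hypothesis then applies.

Otherwise $P_{d-1}$ shows that every degree is at least $2d$. By the density assumption every degree equals $2d$, so every link is $\cp_{d-1}$. Fix $v$. Each $u\in N(v)$ has exactly one neighbor $v_u$ outside $N(v)\cup\{v\}$, namely the vertex opposite to $v$ in $\lk u$. This vertex is adjacent to all of $N(u)\cap N(v)$. Hence $v_u=v_{u'}$ whenever $u$ and $u'$ are adjacent in $\lk v$. Since $\cp_{d-1}$ is connected, all the $v_u$ coincide, and $Y=\cp_d$.
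\end{proof}

Call a set $\cR$ of arrows \emph{closed} if the face of each arrow in $\cR$ is maximal in $X$, and for each $(\sigma,v)\in\cR$ and each of its exits $\rho$ there is an arrow $(\rho,x)\in\cR$ with $x\notin\sigma$.

\begin{lem}\label{lem:closed}
A $d$-face that carries two arrows of a closed set $\cR$ survives every sequence of collapses.
\end{lem}

\begin{proof}
A maximal face can be removed only together with one of its sides. We claim that the face of an arrow in $\cR$ can be removed only together with the base of that arrow. If not, consider the first collapse that removes the face of some $(\sigma,v)\in\cR$ together with an exit $\rho$. Choose $(\rho,x)\in\cR$ with $x\notin\sigma$. The face $\rho\cup\{x\}$ must have been removed earlier, and therefore together with $\rho$. This is absurd, so the claim holds. Two arrows on the same face have different bases, and the lemma follows.
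\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
A \emph{core} is a set of $d$-faces such that no $(d-1)$-face lies in exactly one of them. The union $C$ of all cores is a core. The $d$-faces of any face of dimension greater than $d$ form a strongly connected core, so every $d$-face outside $C$ is maximal. As long as $d$-faces outside $C$ remain, some $(d-1)$-face lies in exactly one remaining $d$-face. That $d$-face is not in $C$, so it can be collapsed. Thus $X$ collapses to a complex $X'$ whose high faces are the members of $C$ and all faces of $X$ of dimension greater than $d$.

\smallskip
{\bf The components of $C$ are small.}
Let $S$ be a strongly connected component of $C$. We show that $S$ has at most $\ell$ vertices, using a closure argument in the style of \cite{SS}. Put $\xi(U)=e(U)-d|U|+K$, so that $\xi(U)\le K$ when $|U|\le\ell$. Start with $U$ equal to a member of $S$, for which $\xi(U)=0$. While it is possible, add at most $2r$ vertices to $U$ so as to increase $\xi$. By the choice of $\ell$ this happens at most $K$ times. The final set $U$ has at most $\ell$ vertices, and
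\begin{equation}\label{eq:sat}
\xi(U\cup W)\le\xi(U)\quad\text{whenever }|W|\le2r .
\end{equation}

Suppose that some member of $S$ is not contained in $U$. By strong connectivity there is an arrow $(\sigma,v)$ whose face is in $S$, with $\sigma\subseteq U$ and $v\notin U$. We grow a tree from it, keeping all its faces in $C$ and all its nodes outside $U$. Let $w$ be a node of depth less than $r$ with no child at an exit $\rho$. Since $C$ is a core, $\rho\cup\{x\}\in C$ for some $x\notin\sigma_w$.

Suppose that $x$ lies in $U$ or is a node. Let $W$ consist of $w$, of $x$ if it is a node, and of their ancestors, so that $|W|\le2r$. The set $U\cup W$ spans $d|W|$ tree edges that are not inside $U$, and Lemma~\ref{lem:collision} supplies one more edge of $U\cup W$ that is not inside $U$. This contradicts \eqref{eq:sat}. Hence we can attach $x$ at $\rho$. Continuing, we obtain a full tree of depth $r$, contrary to hypothesis. So all vertices of $S$ lie in $U$.

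\smallskip
{\bf Collapsing the components.}
Let $\overline S$ be the set of faces of $X$ that contain a member of $S$. Every $d$-face of a member of $\overline S$ belongs to $S$, so $\overline S\subseteq X[U]$. The sets $\overline S$ partition the high faces of $X'$, and no face of dimension at least $d-1$ lies in members of two of them.

Take a sequence of high collapses of $X[U]$ given by Lemma~\ref{lem:small}, and keep only the steps $(\sigma,\tau)$ with $\tau\in\overline S$. The discarded steps remove no member of $\overline S$. For a retained step, every high face of $X'$ containing $\sigma$ is in $\overline S$. So the retained steps can be performed in $X'$, and they remove no high face outside $\overline S$. After we do this for each $S$, every remaining high face is a $d$-face of a copy of $\cp_d$.

\smallskip
{\bf The cross-polytopes.}
Note that $\ell\ge4d+3$. The graph of $\cp_d$ has exactly $d$ edges per vertex, and each of its nonempty proper subgraphs has fewer. Two distinct copies with a common vertex would therefore violate the density assumption. So would a copy with an additional edge, or a copy with an outside vertex adjacent to $d+1$ of its vertices. Hence the copies are disjoint and their $d$-faces are maximal. The arrows on these faces form a closed set, so the faces survive by Lemma~\ref{lem:closed}.
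\end{proof}

We now turn to random graphs. Call $G$ \emph{sparse} if $e(U)\le d|U|$ whenever $|U|\le\sqrt{\log n}$. For $c>0$ let
$$\phi_c(y)=(1-e^{-cy})^d .$$
The substitution $t=cy$ shows that if $c<\gamma_d$, then $\phi_c(y)<y$ for all $y>0$.

\begin{lem}\label{lem:sub}
Suppose that $np^d\to c<\infty$. Then w.h.p.\ $G$ is sparse. If $c<\gamma_d$, then w.h.p.\ $G$ contains no full tree of depth $\lceil3\log\log n\rceil$.
\end{lem}

\begin{proof}
The expected number of sets of size $u$ with more than $du$ edges is at most
$$n^u\binom{u^2}{du+1}p^{du+1}\le p\,(np^d)^u\,u^{2du+2}.$$
The sum over $u\le\sqrt{\log n}$ is at most $p\,n^{o(1)}$, which tends to $0$.

Now fix $c'$ with $c<c'<\gamma_d$. Let $y_r$ be the probability that a full tree of depth $r$ can be grown from a given arrow, conditional on that arrow being present. For a $d$-element set $\rho$, regard the edges inside $\rho$ as present, and let $E_\rho$ be the event that a full tree of depth $r$ can be grown from some arrow with base $\rho$. Each candidate vertex succeeds with probability $p^dy_r$. By Harris's inequality, for large $n$,
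$$\Prob(E_\rho)\le1-(1-p^dy_r)^n\le1-e^{-c'y_r}.$$
A full tree of depth $r+1$ contains edge-disjoint witnesses for the events $E_\rho$ at the $d$ exits of its root. So the BK inequality gives $y_{r+1}\le\phi_{c'}(y_r)$.

It follows that $y_r\le a_r$, where $a_0=1$ and $a_{r+1}=\phi_{c'}(a_r)$. The sequence $a_r$ decreases to $0$, and $a_{r+1}\le(c')^da_r^2$. Hence $(c')^da_r\le\exp(-2^{r-r_0})$ for all $r\ge r_0$, where $r_0$ is a constant. For $r=\lceil3\log\log n\rceil$ we have $2^r\ge\log^2n$, and a union bound over at most $n^{d+1}$ arrows finishes the proof.
\end{proof}

In Lemmas \ref{lem:compare}--\ref{lem:super} we assume that $\lambda=np^d\to c\in(\gamma_d,\infty)$ and that $n$ is large. Let $t$ attain the minimum that defines $\gamma_d$. Differentiation gives $e^t-1=dt$, so $t>1$. Put
$$y=(1-e^{-t})^d=\left(1+\frac1{dt}\right)^{-d}>\frac1e .$$
Then $\phi_{\gamma_d}(y)=y$. Fix $q<1$ and $c'$ with $\gamma_d<c'<qc$, and define $\eta>0$ by $\phi_{c'}(y)=y+2\eta$. Choose an integer $L=O(\log\log n)$ with $\eta q^{-L}\ge\log^2n$.

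The \emph{greedy tree} $T_h(\sigma,v)$ is grown from $(\sigma,v)$ by visiting the exits of the nodes of depth less than $h$ in breadth-first order. At each exit $\rho$ we attach all unused vertices of $N(\rho)$. Exits and children are ordered using the vertex labels. The \emph{shape} of a tree records the number of children at each exit. Let $\cT_h$ be the random shape in which every node of depth less than $h$ has an independent Poisson$(\lambda)$ number of children at each of its $d$ exits.

A shape is \emph{tame} if no exit has more than $\log n$ children. A tame shape of depth at most $2L$ has $n^{o(1)}$ nodes. The shape $\cT_{2L}$ is tame w.h.p., since its expected size is polylogarithmic in $n$.

\begin{lem}\label{lem:compare}
Let $h\le2L$. Condition on the presence of one given arrow, or of two given vertex-disjoint arrows.
\begin{enumerate}
\item[(i)] For one arrow, each tame shape is taken by its greedy tree $T_h$ with $1+o(1)$ times the probability that it is taken by $\cT_h$, uniformly over the shapes.
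\item[(ii)] In both cases the greedy trees $T_h$ w.h.p.\ have no extra edges. The law of their shapes is within total variation distance $o(1)$ of the law of independent copies of $\cT_h$.
\end{enumerate}
\end{lem}

\begin{proof}
If there are two arrows, grow the trees one after the other, refusing any vertex already used by either tree. Suppose that the shapes are tame so far, that exits $\rho_1,\dots,\rho_i$ have been visited, and that $\rho$ is next. All we know about the edges at an unused vertex $x$ is that $x\notin N(\rho_j)$ for $j\le i$. For different $x$ these conditions involve disjoint sets of edges. So the unused vertices lie in $N(\rho)$ independently, with a common probability $p'$.

Harris's inequality gives $p'\le p^d$. Each $\rho_j$ has a vertex outside $\rho$, so $p'\ge p^d(1-ip)$. The number of children at $\rho$ is therefore binomial, with $n-n^{o(1)}$ trials and mean $\lambda(1+O(n^{-1/d+o(1)}))$. It takes each value up to $\log n$ with $1+O(n^{-1/d+o(1)})$ times the Poisson probability. Multiplying over $n^{o(1)}$ steps proves (i), and also its analogue for the two trees grown in this way.

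Given a tame outcome of the procedure, we know that the tree edges are present and that a decreasing event holds for the other edges. By Harris's inequality, the probability of a non-tree edge between used vertices is at most $p\,n^{o(1)}=o(1)$. If there is no such edge, then neither tree refused a vertex because of the other, and both are greedy trees. This proves (ii).
\end{proof}

Let $T$ be a shape of depth at most $L$, and let $M$ be a set of nodes of depth $L$. We say that $M$ \emph{supports} its own members, and that it supports a node of depth less than $L$ if it supports a child at each exit of that node. Now let $M$ be a $y$-random set of nodes of depth $L$. Let $g(T)$ be the probability that $M$ does not support the root. Let $s(T)$ be the probability that $M$ supports the root after each other node has been deleted, along with its branch, independently with probability $1-q$. Call $T$ \emph{robust} if $s(T)\ge\eta$.

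\begin{lem}\label{lem:robust}
The shape $\cT_L$ is robust with probability at least $y+\eta$. Every robust shape $T$ satisfies $g(T)\le e^{-\log^2n}$.
\end{lem}

\begin{proof}
Define $s_u$ and $g_u$ in the same way for the branch of a node $u$. At depth $L$ we have $s_u=1-g_u=y$. At smaller depths,
$$s_u=\prod_\rho b_\rho,\qquad b_\rho=1-\prod_{w}(1-qs_w),\qquad 1-g_u=\prod_\rho\Big(1-\prod_wg_w\Big),$$
where $\rho$ ranges over the exits of $u$ and $w$ over the children at $\rho$. In $\cT_L$ this gives $\E s_u=\phi_{q\lambda}(\E s_w)$. By induction $\E s(\cT_L)\ge y+2\eta$. Since $s\le1$, the first assertion follows.

For the second, it suffices to show that $g_u\le(1-s_u)^{q^{-j}}$ when $u$ has depth $L-j$. This is an equality for $j=0$. Let $j\ge1$, $m=q^{-j}$ and $\psi(b)=1-(1-b)^m$. With $z=1/(1-b)$ we have
$$\frac{b\,\psi'(b)}{\psi(b)}=\frac{m(z-1)}{z^m-1},$$
which is nonincreasing in $b$ because $z^m$ is convex. Hence $\psi(ab)/\psi(a)$ is nondecreasing in $a$, and so $\psi(ab)\le\psi(a)\psi(b)$ for $a,b\in[0,1]$. By induction and Bernoulli's inequality, each child $w$ satisfies $g_w\le(1-s_w)^{qm}\le(1-qs_w)^m$. Therefore
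$$1-g_u\ge\prod_\rho\psi(b_\rho)\ge\psi(s_u),$$
as required.
\end{proof}

Call an arrow \emph{good} if its greedy tree $T_L$ is robust and has no extra edges. Let $f_d$ be the number of $d$-faces of $X$.

\begin{lem}\label{lem:super}
With high probability $f_d>0$, there are at least $(d+1)f_d/e$ good arrows, and some closed set contains all of them.
\end{lem}

\begin{proof}
{\bf Counting.}
We have $\E f_d=\binom n{d+1}p^K\to\infty$. The expected number of pairs of $d$-faces sharing exactly $j\ge1$ vertices is $O\big((\E f_d)^2/(n^jp^{\binom j2})\big)=o((\E f_d)^2)$. By Lemma~\ref{lem:compare}(ii) and Chebyshev's inequality, w.h.p.\ $f_d=(1+o(1))\E f_d$, and the number of good arrows is $(\beta+o(1))(d+1)\E f_d$. Here $\beta\ge y+\eta>1/e+\eta$ is the probability that $\cT_L$ is robust.

\smallskip
{\bf Excluding exceptional shapes.}
For a shape of depth at most $2L$, let $M^*$ be the set of nodes of depth $L$ whose branches are robust. Call the shape \emph{exceptional} if its truncation $T$ at depth $L$ is robust, but $M^*\setminus B$ fails to support the root of $T$ for some set $B$ of at most $2K$ nodes of depth $L$.

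In $\cT_{2L}$, condition on a tame robust truncation $T$. Then $M^*$ contains a $y$-random set $M$. For a fixed $B$,
$$(1-y)^{|B|}\,\Prob(M\setminus B\text{ does not support the root})\le g(T)\le e^{-\log^2n}.$$
There are $n^{o(1)}$ choices for $B$. So $\cT_{2L}$ is tame and exceptional with probability at most $n^{o(1)}e^{-\log^2n}$. Also, by a union bound, w.h.p.\ every $d$ vertices of $G$ have at most $\log n$ common neighbors, so that all greedy trees are tame. By Lemma~\ref{lem:compare}(i) and another union bound, w.h.p.\ no tree $T_{2L}(\sigma,v)$ is exceptional. Assume this, and assume that $G$ is sparse.

\smallskip
{\bf Good arrows are supported by good arrows.}
Let $(\sigma,v)$ be good. The tree $T_{2L}(\sigma,v)$ has at most $K$ extra edges. Otherwise $\sigma$, the ends of $K+1$ extra edges and their ancestors would form a set $U$ of size $O(L)$ with $e(U)>d|U|$. Let $B$ be the set of nodes of depth $L$ whose branch contains an end of an extra edge. Then $|B|\le2K$.

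Let $u\notin B$ have depth $L$, and let $\rho$ be an exit of a node $w$ of depth less than $2L$ in the branch of $u$. Every vertex of $N(\rho)$ is used, so by Lemma~\ref{lem:collision} it lies in $\sigma_w$ or is attached at $\rho$. It follows that $T_L(\sigma_u,u)$ is exactly the branch of $u$, and that it has no extra edges. Thus $(\sigma_u,u)$ is good for every $u\in M^*\setminus B$. Since the shape is not exceptional, the nodes of depth $L$ whose arrows are good support the root of $T_L(\sigma,v)$.

\smallskip
{\bf The closed set.}
For each good arrow, take the nodes $w$ of depth less than $L$ in its tree $T_L$ that are supported in this way, and put their arrows $(\sigma_w,w)$ into $\cR$. Then $\cR$ contains every good arrow. At each exit of such a node $w$ there is a supported child. The arrow of this child is in $\cR$, either by definition or because it is good.

It remains to see that $\sigma_w\cup\{w\}$ is maximal. A vertex adjacent to all of it would lie in $N(\rho)$ for all $d\ge2$ exits $\rho$ of $w$. It would be used, but attached at no more than one of them. Lemma~\ref{lem:collision} would then give an extra edge in the tree of a good arrow. So $\cR$ is closed.
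\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion of (a) follows from Lemma~\ref{lem:sub} and Theorem~\ref{thm:det}. It shows that w.h.p.\ $X$ is $d$-collapsible exactly when it contains no copy of $\cp_d$. The graph of $\cp_d$ is strictly balanced, with $2d+2$ vertices, $d(2d+2)$ edges and $2^{d+1}(d+1)!$ automorphisms. So the number of copies is asymptotically Poisson with mean $c^{2d+2}/(2^{d+1}(d+1)!)$, by \cite[Theorem 3.19]{JLR}, or by Markov's inequality if $c=0$.

For (b), let $m$ be the number of $d$-faces that carry at least two good arrows. There are at most $f_d+dm$ good arrows, so Lemma~\ref{lem:super} gives
$$\frac m{f_d}\ge\frac{(d+1)/e-1}{d}\ge\frac{3/e-1}2>\frac1{20}.$$
These faces survive by Lemma~\ref{lem:closed}.

For (c), by passing to subsequences and using (b), we may assume that $np^d\to\infty$. The largest $j$ with $np^j\ge j+2$ satisfies $d\le j\le1/\epsilon$, and we may assume that it is constant. Since $np^{j+1}<j+3$, Theorem~\ref{thm:kahle}(ii) gives $H_j(X;\Q)\ne0$ w.h.p. Hence $X$ is not $d$-collapsible.
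\end{proof}

\section{The Bouquet of Spheres Conjecture}\label{sec:bouquet}

Kahle \cite{K14} proved the rational version of his conjecture by spectral methods, which do not detect torsion. The restriction $k\ge3$ is necessary, since for $k=2$ the complex is not simply connected \cite{Babson,CFH}. Given collapsibility, the missing step is the vanishing of integer homology below degree $k$.

\begin{thm}\label{thm:integer}
Fix $d\ge1$ and $\epsilon>0$. If $np^d\ge(\frac{d+1}2+\epsilon)\log n$, then w.h.p.\ $X\sim X(n,p)$ satisfies $\rH_j(X;\Z)=0$ for all $j\le d-1$.
\end{thm}

The constant is optimal by Theorem~\ref{thm:kahle}(ii). The corresponding statement was known over $\Q$ \cite{K14}, and over $\Z/2$ for $d=2$ \cite{DHK}. Over $\Z$, the best earlier bound we know of is Theorem~\ref{thm:kahle}(i). For $Y_d(n,p)$ the integer threshold was found in \cite{HKP,LP,NP}. From Hoffman, Kahle and Paquette \cite{HKP} we borrow the plan of first killing the rank and then using a determinant bound on the torsion.

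We add the vertices one at a time, and show that a new vertex kills a definite proportion of the remaining homology. The induction on $d$ needs the following quantitative statement.

\begin{prop}\label{prop:tail}
For every $d\ge0$ and $\delta\in(0,1)$ there are $C,p_0>0$ with the following property. Let $X\sim X(n,p)$ with $p\le p_0$, let $S$ be an independent $q$-random subset of $[n]$ for some $q\in[0,1]$, and put $\nu=qn$. Then
$$\Prob\big(X[S]\text{ is not $(d-1)$-acyclic}\big)\le C\big(1+\nu^dp^{\binom d2}\big)e^{-(1-\delta)\nu p^d}.$$
If $d\ge3$, the same bound holds for the probability that $X[S]$ is not simply connected.
\end{prop}

The proof uses two lemmas. The first is an acyclic carrier construction. It produces generating cycles that each have at most $d$ vertices outside a fixed set.

\begin{lem}\label{lem:cone}
Let $d\ge1$, let $Y$ be a clique complex, and let $A$ be a set of vertices. Suppose that $Y[A\cap N(\rho)]$ is $(d-2-|\rho|)$-acyclic for every face $\rho$ with $0\le|\rho|\le d-1$. Then there is a homomorphism $\Pi$ from the $(d-1)$-chains of $Y$ to its reduced $(d-1)$-cycles that fixes every cycle and sends each face $\sigma$ to a cycle in $Y[A\cup\sigma]$.
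\end{lem}

\begin{proof}
For disjoint sets $\alpha,\beta$ whose union is a face with at most $d-1$ vertices, put $Y_{\alpha,\beta}=Y[(A\cap N(\alpha))\cup\beta]$. We show by induction on $|\beta|$ that $Y_{\alpha,\beta}$ is $(d-2-|\alpha|)$-acyclic. For $\beta=\emptyset$ this is the hypothesis. Otherwise take $b\in\beta$ and let $\beta'=\beta\setminus\{b\}$. If $b\in A$, then $Y_{\alpha,\beta}=Y_{\alpha,\beta'}$. If $b\notin A$, then deleting $b$ leaves $Y_{\alpha,\beta'}$, and the link of $b$ is $Y_{\alpha\cup\{b\},\beta'}$, so \eqref{eq:MV} applies. In particular $Y[A\cup\rho]$ is $(d-2)$-acyclic for every face $\rho$ with $|\rho|\le d-1$.

We work in the augmented chain complex. For the faces $\rho$ with $0\le|\rho|\le d-1$, in order of size, choose chains $D\rho$ in $Y[A\cup\rho]$ with
$$\partial D\rho=\rho-D\partial\rho,$$
extending $D$ linearly. This is possible because, by induction, the right side is a cycle of dimension at most $d-2$ in $Y[A\cup\rho]$. The map $\Pi\sigma=\sigma-D\partial\sigma$ has the required properties.
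\end{proof}

\begin{lem}\label{lem:group}
Let $Q$ be an abelian group generated by $h_1,\dots,h_r$. Let $\mu$ denote either the rank or, if $Q$ is finite, the base $2$ logarithm of the order. If a random set $I$ contains each index with probability at least $\kappa$, then
$$\E\,\mu\big(Q/\langle h_i:i\in I\rangle\big)\le(1-\kappa)\mu(Q).$$
\end{lem}

\begin{proof}
Let $Q^i=\langle h_1,\dots,h_i\rangle$, so that $\mu(Q)=\sum_i\mu(Q^i/Q^{i-1})$. The images of the $Q^i$ filter the quotient group. The $i$th factor of this filtration is a quotient of $Q^i/Q^{i-1}$, and it is trivial if $i\in I$. Now take expectations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
We use induction on $d$. For $d=0$ the probability is $(1-q)^n\le e^{-\nu}$. Let $d\ge1$, and let $\epsilon>0$ be small in terms of $d$ and $\delta$. We take $p_0$ small and $\lambda_0$ large in terms of $d$ and $\epsilon$. The size of $S$ lies in $(1\pm\epsilon)\nu$ except with probability $2e^{-\epsilon^2\nu/3}\le2e^{-\nu p^d}$. By conditioning on $S$, it therefore suffices to treat the case $q=1$.

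Put $\lambda=np^d$, $F_j=n^jp^{\binom j2}$ and $F=F_d=n^{(d+1)/2}\lambda^{(d-1)/2}$. The bound is trivial if $\lambda\le\lambda_0$, by the choice of $C$. It is also trivial if $1\le\lambda\le\log n$, since then $F\ge n\ge e^\lambda$. So assume that $\lambda\ge\max(\lambda_0,\log n)$. Then $n$ is large, $F\ge n$, and $1=F_0\le F_1\le\dots\le F_d$.

Call a probability \emph{small} if it is at most $C'Fe^{-(1-O(\epsilon))\lambda}$, where $C'$ depends on $d$ and $\epsilon$, and the implied constant depends only on $d$. We must show that the probabilities in the proposition are small. By induction, the probability that $X$ is not $(d-2)$-acyclic is small. It remains to consider $\rH_{d-1}(X)$ and the fundamental group.

\smallskip
{\bf Exposing the last vertices.}
Let $X_v=X[\{1,\dots,v\}]$ and $Q_v=\rH_{d-1}(X_v)$. Put
$$m=\lfloor\epsilon n\rfloor,\qquad\theta=\frac{\epsilon^{d+1}}{4d+4},\qquad\kappa=\frac{(\epsilon p)^d}\theta .$$
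Then $\kappa m/2\ge(d+1)\lambda$. We may assume $p_0\le\theta$, so that $\kappa<1$.

Call $v$ \emph{late} if $v>n-2m$. For each late $v$ we generate the set $S_v$ of its neighbors in $[v-1]$ as follows, independently of the past. Let $A_v$ be $(1-2\epsilon)p$-random, and let $R_v$ be $\theta$-random and independent of $A_v$. Given these sets, let $B_v$ contain each vertex of $R_v$ with probability $\epsilon p/\theta$ and each other vertex with probability $\epsilon p$, all independently. The vertices of $[v-1]$ lie in $A_v\cup B_v$ independently, each with probability at most $p$. By adding further vertices at random we obtain a $p$-random set $S_v\supseteq A_v\cup B_v$.

Call $v$ \emph{smooth} if $X[S_v]$ is $(d-2)$-acyclic. Call $v$ \emph{useful} if the following two conditions hold. They depend only on $X_{v-1}$, $A_v$ and $R_v$.
\begin{enumerate}
\item[(U1)] The hypothesis of Lemma~\ref{lem:cone} holds for $Y=X_{v-1}$ and $A=A_v$.
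\item[(U2)] Modulo boundaries in $X_{v-1}$, every $(d-1)$-face of $X_{v-1}$ is an integer combination of faces that meet $R_v$.
\end{enumerate}

\smallskip
{\bf Late vertices are smooth and usually useful.}
We have $(np)^{d-1}p^{\binom{d-1}2}=F/n\ge1$. So by induction and a union bound, the probability that some late vertex is not smooth is small.

Fix a late vertex $v$. For (U1), let $0\le j\le d-1$ and put $i=d-1-j$. The expected number of faces $\rho$ with $j$ vertices is at most $F_j$. Given that $\rho$ is a face, $A_v\cap N(\rho)$ is a $(1-2\epsilon)p^{j+1}$-random subset of $[v-1]\setminus\rho$, independent of the edges inside $[v-1]\setminus\rho$. We apply the inductive hypothesis with $i$ in place of $d$. Since
$$F_j\Big(1+(np^j)^ip^{\binom i2}\Big)=F_j+F_{d-1}\le2F,$$
the probability that (U1) fails is small.

For (U2), the expected number of $(d-1)$-faces is at most $F$. Condition on a given set $\sigma\subseteq[v-1]$ being such a face. Expose $R=R_v\setminus\sigma$ and the edges between $\sigma$ and $R$. For $u\in\sigma$ let $R^u=R\cap N(\sigma\setminus\{u\})$. Since $np^{d-1}\ge\lambda/p_0$, the Chernoff bounds show that, except with probability $(d+1)e^{-\lambda}$, we have $|R|\le2\theta n$ and $|R^u|\ge\theta np^{d-1}/4$ for all $u$.

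In that case there are $(1-O(\epsilon))n$ vertices $w\in[v-1]\setminus(R\cup\sigma)$. Independently, each of them lies in $N(\sigma)$ and has a neighbor in every $R^u$ with probability at least
$$p^d\big(1-de^{-\theta\lambda/4}\big)\ge(1-\epsilon)p^d .$$
So such a $w$ exists except with probability $e^{-(1-O(\epsilon))\lambda}$. The boundary of $\sigma\cup\{w\}$ then expresses $\sigma$ in terms of the faces $\sigma_u=(\sigma\setminus\{u\})\cup\{w\}$. Each $\sigma_u$ has a common neighbor $x\in R^u$, and the boundary of $\sigma_u\cup\{x\}$ expresses $\sigma_u$ in terms of faces containing $x$. Hence the probability that (U2) fails is small.

Split the late vertices into two consecutive blocks of length $m$. By Markov's inequality, the probability that some block has fewer than $m/2$ useful vertices is small.

\smallskip
{\bf Killing the homology.}
If $v$ is smooth, then by \eqref{eq:MV} the group $Q_v$ is the quotient of $Q_{v-1}$ by the cycles in $X[S_v]$. Suppose that $v$ is useful, and let $\Pi$ be given by Lemma~\ref{lem:cone}. Since $\Pi$ fixes cycles, and in particular boundaries, (U2) shows that $Q_{v-1}$ is generated by the cycles $\Pi\sigma$ for which $\sigma$ meets $R_v$. Given the past, $A_v$ and $R_v$, each such $\sigma$ is contained in $B_v$ with probability at least $\kappa$. When this happens, $\Pi\sigma$ lies in $X[S_v]$.

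Consider a block $\{a+1,\dots,a+m\}$. Let $\mu$ be as in Lemma~\ref{lem:group} for the group $Q_a$, and let $u_v$ be the number of useful vertices among $a+1,\dots,v$. Define
$$Z_v=(1-\kappa)^{-u_v}\mu(Q_v)$$
if $a+1,\dots,v$ are all smooth, and $Z_v=0$ otherwise. By Lemma~\ref{lem:group} and the last paragraph, $Z_v$ is a supermartingale. A nonzero value of $\mu$ is at least $1$. So, given the past up to $a$, the probability that the whole block is smooth, $u_{a+m}\ge m/2$ and $\mu(Q_{a+m})\ne0$ is at most
\begin{equation}\label{eq:decay}
\mu(Q_a)\,e^{-\kappa m/2}\le\mu(Q_a)\,n^{-d}e^{-\lambda}.
\end{equation}

In the first block we let $\mu$ be the rank, which is at most $n^d$. By \eqref{eq:decay}, the group $Q_{n-m}$ is finite except with small probability. When it is finite, it is the torsion subgroup of the cokernel of the boundary map $\partial_d$ of $X_{n-m}$. Its order therefore divides every nonzero minor of $\partial_d$ of the largest possible size. The columns of $\partial_d$ have length $\sqrt{d+1}$, so Hadamard's inequality gives $\log_2|Q_{n-m}|\le dn^d$. In the second block we let $\mu$ be the logarithm of the order. Then \eqref{eq:decay} shows that $Q_n=0$ except with small probability.

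\smallskip
{\bf The fundamental group.}
Let $d\ge3$. Except with small probability, $X$ is connected, and the vertex $n$ is smooth and satisfies (U1). The link of $n$ is then connected, so every loop is homotopic to an edge loop $x_1x_2\cdots x_rx_1$ in $X_{n-1}$. By (U1) we can choose $a_i\in A_n\cap N(\{x_i,x_{i+1}\})$, and join $a_{i-1}$ to $a_i$ by a path in $X[A_n\cap N(x_i)]$, with indices taken modulo $r$. These paths form a loop that is freely homotopic to the original one. It lies in the link of $n$, so it is null-homotopic in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integer}]
Let $\lambda=np^d$. If $\delta$ is small enough in terms of $d$ and $\epsilon$, then
$$\big(1+n^{(d+1)/2}\lambda^{(d-1)/2}\big)e^{-(1-\delta)\lambda}\to0 .$$
So Proposition~\ref{prop:tail} with $q=1$ covers $p\le p_0$. Theorem~\ref{thm:kahle}(i) covers $p>p_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bouquet}]
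Suppose that $np^{k+1}\to c<\gamma_{k+1}$, so that $p\to0$. By Proposition~\ref{prop:tail} and the preceding estimate with $d=k$, w.h.p.\ $X$ is simply connected and $(k-1)$-acyclic. By Theorem~\ref{thm:main}(a), w.h.p.\ $X$ collapses to a complex $Y$ of dimension at most $k+1$ whose $(k+1)$-faces are those of the disjoint copies of $\cp_{k+1}$. If $c=0$, then w.h.p.\ there are no such copies.

Delete one $(k+1)$-face from each copy to obtain a complex $Y'$. The boundary of each deleted face bounds a ball in $Y'$. So $X$ is homotopy equivalent to the wedge of $Y'$ with one $(k+1)$-sphere for each copy. In particular $Y'$ is simply connected and $(k-1)$-acyclic. The remaining $(k+1)$-faces of each copy can be collapsed one after another, starting next to the deleted face. Hence $Y'$ is homotopy equivalent to a $(k-1)$-connected complex of dimension at most $k$. By the theorems of Hurewicz and Whitehead, it is homotopy equivalent to a bouquet of $k$-spheres.
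\end{proof}

We have not treated the critical case $np^d\to\gamma_d$. Nor have we located the threshold at which $H_d(X)$ ceases to be generated by cross-polytopes. Theorem~\ref{thm:main} shows only that this does not happen below $\gamma_d$.

\begin{thebibliography}{99}

\bibitem{AL} L.~Aronshtam and N.~Linial, The threshold for $d$-collapsibility in random complexes, \emph{Random Structures Algorithms} 48 (2016), 260--269.

\bibitem{ALLM} L.~Aronshtam, N.~Linial, T.~{\L}uczak and R.~Meshulam, Collapsibility and vanishing of top homology in random simplicial complexes, \emph{Discrete Comput. Geom.} 49 (2013), 317--334.

\bibitem{Babson} E.~Babson, Fundamental groups of random clique complexes, preprint, 2012.

\bibitem{BK} J.~van den Berg and H.~Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985), 556--569.

\bibitem{CFH} A.~Costa, M.~Farber and D.~Horak, Fundamental groups of clique complexes of random graphs, \emph{Trans. London Math. Soc.} 2 (2015), 1--32.

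\bibitem{DHK} B.~DeMarco, A.~Hamm and J.~Kahn, On the triangle space of a random graph, \emph{J. Comb.} 4 (2013), 229--249.

\bibitem{HKP} C.~Hoffman, M.~Kahle and E.~Paquette, The threshold for integer homology in random $d$-complexes, arXiv:1308.6232.

\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{K09} M.~Kahle, Topology of random clique complexes, \emph{Discrete Math.} 309 (2009), 1658--1671.

\bibitem{K14} M.~Kahle, Sharp vanishing thresholds for cohomology of random flag complexes, \emph{Ann. of Math.} 179 (2014), 1085--1107.

\bibitem{Kogan} J.~V.~Kogan, Collapsibility in multiparametric models of random simplicial complexes, arXiv:2606.15276.

\bibitem{LP} T.~{\L}uczak and Y.~Peled, Integral homology of random simplicial complexes, arXiv:1607.06985.

\bibitem{Malen} G.~Malen, Collapsibility of random clique complexes, arXiv:1903.05055.

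\bibitem{Newman} A.~Newman, One-sided sharp thresholds for homology of random flag complexes, arXiv:2108.04299.

\bibitem{NP} A.~Newman and E.~Paquette, The integer homology threshold in $Y_d(n,p)$, arXiv:1808.10647.

\bibitem{Riordan} O.~Riordan, The $k$-core and branching processes, \emph{Combin. Probab. Comput.} 17 (2008), 111--136.

\bibitem{SS} S.~Shelah and J.~Spencer, Zero-one laws for sparse random graphs, \emph{J. Amer. Math. Soc.} 1 (1988), 97--115.

\end{thebibliography}

\end{document}
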